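\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\F}{\mathsf F}
\newcommand{\bR}{\beta_{\mathrm R}}
\newcommand{\hw}{h_{\mathrm w}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Wetting and roughening in the Discrete Gaussian model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Place the Discrete Gaussian surface on $\Z^2$, at inverse temperature $\beta$, above a hard wall that pays a reward $h$ for each contact. The model has a wetting transition if the threshold $\hw$ for binding the surface to the wall is positive. Its two closest relatives, the Solid-On-Solid model and the real-valued free field, have one at every temperature.

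We show that the Discrete Gaussian model has a wetting transition if and only if it is rough. If $\bR$ is the roughening point, then $\hw=0$ for all $\beta>\bR$, while $e^{\hw}-1\asymp\beta^{-1/2}$ for all $\beta\le\bR$. In particular, $\hw$ jumps at $\bR$. For every $\beta>\bR$, the free energy vanishes as
$\exp[-(\frac1{8\pi\beta}+o(1))\log^2(1/h)\log\log(1/h)]$ when $h\downarrow0$. This rate comes from the harmonic pinnacles of Lubetzky, Martinelli and Sly, through which the surface touches the wall.

We also settle the problem in dimensions $d\geq3$, and extend the planar dichotomy to the potentials $|\nabla\eta|^p$ with $1<p<2$.
\end{abstract}
\maketitle

\section{Introduction}

A height function on a finite set $\Lambda\subset\Z^d$ is a map $\eta:\Z^d\to\Z$ that vanishes outside $\Lambda$. The \emph{Discrete Gaussian} (DG) model, or integer-valued Gaussian free field, is the law
\begin{equation}\label{eq:DG}
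\pi_\Lambda(\eta)=\frac1{Z_\Lambda}e^{-\beta\cH(\eta)},\qquad \cH(\eta)=\sum_{x\sim y}(\eta_x-\eta_y)^2,
\end{equation}
where $\beta>0$ and each nearest-neighbor bond is counted once. For $d=2$ there is a \emph{roughening point} $\bR\in(0,\infty)$. The variance of the height at the center of a growing box stays bounded if $\beta>\bR$ (the \emph{rigid} phase) and diverges logarithmically if $\beta\le\bR$ (the \emph{rough} phase). The existence of the rough phase is due to Fr\"ohlich and Spencer~\cite{FS}, and this precise description to \cite{AHPS,Lam}.

A hard wall at height $0$ repels the surface. Bricmont, El Mellouki and Fr\"ohlich~\cite{BMF} showed that this happens even at low temperature, where Lubetzky, Martinelli and Sly~\cite{LMS} later found the exact height; see \cite{CL} for recent refinements. The \emph{wetting problem} asks whether the repulsion survives when the wall is slightly attractive. Let $\Lambda_L=\{1,\dots,L\}^d$, let $N(\eta)$ be the number of \emph{contacts}, i.e., of sites $x\in\Lambda_L$ with $\eta_x=0$, and for $h\ge0$ put
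\begin{equation}\label{eq:F}
W_L(h)=\pi_{\Lambda_L}\big[e^{hN};\,\eta\ge0\big],\qquad \F(h)=\lim_{L\to\infty}L^{-d}\log W_L(h).
\end{equation}
(We write $\mu[X]$ for the $\mu$-expectation of $X$, and $\mu[X;A]$ for $\mu[X\mathbf 1_A]$.) The \emph{free energy} $\F$ is convex and non-decreasing, $\F(0)=0$, and its derivative is the density of contacts. The surface is therefore bound to the wall above the threshold
\[
\hw=\hw(\beta)=\sup\{h\ge0:\F(h)=0\},
\]
and the model is said to have a \emph{wetting transition} if $\hw>0$. See \cite{IV,Vel06} for surveys.

\begin{question}\label{q:1}
For which $\beta$ does the DG model have a wetting transition?
\end{question}
\begin{question}\label{q:2}
When it has none, how does $\F(h)$ vanish as $h\downarrow0$?
\end{question}

The answers are known for two neighboring models. The first is the Solid-On-Solid (SOS) model, with $|\eta_x-\eta_y|$ in place of $(\eta_x-\eta_y)^2$. Chalker~\cite{Cha} proved in 1982 that it has $\hw>0$ at every temperature. For large $\beta$, Lacoin~\cite{Lac1,Lac2} computed $\hw$ and, following \cite{ADM}, established an infinite sequence of layering transitions. The critical and the disordered SOS models are treated in \cite{CGL,Choi}.

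The second is the real-valued Gaussian free field (GFF). It has no wetting transition for $d\ge3$, by a theorem of Bolthausen, Deuschel and Zeitouni~\cite{BDZ} (see also \cite{CM}), and Giacomin and Lacoin~\cite{GL} answered Question~\ref{q:2} in that case. For $d=2$, Caputo and Velenik~\cite{CV} proved that it does have one.

The planar DG model shares its state space with the first model and its Hamiltonian with the second, so one might expect $\hw>0$ for all $\beta$. Neither proof carries over. Chalker's needs a Lipschitz potential, and that of \cite{CV} rests on an estimate of \cite{DMRR} for the real-valued field. To our knowledge, Question~\ref{q:1} had not been answered at any temperature.

\subsection{The wetting threshold}
Our first result answers it at all temperatures, including the roughening point.

\begin{maintheorem}\label{thm:1}
Let $d=2$. There is an absolute constant $c>0$ such that
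\begin{enumerate}
\item[(i)] if $\beta>\bR$, then $\hw(\beta)=0$;
\item[(ii)] if $\beta\le\bR$, then $c\,\beta^{-1/2}\le e^{\hw(\beta)}-1\le\sqrt\pi\,\beta^{-1/2}$.
\end{enumerate}
Thus the DG model has a wetting transition if and only if it is rough.
\end{maintheorem}

\begin{remark}
The threshold is bounded away from $0$ on $(0,\bR]$ and vanishes on $(\bR,\infty)$. It is therefore discontinuous at $\bR$, although the roughening transition itself is expected to be of infinite order.
\end{remark}

\subsection{Critical behavior in the rigid phase}
Part (i) of Theorem~\ref{thm:1} follows from our answer to Question~\ref{q:2}.

\begin{maintheorem}\label{thm:2}
Let $d=2$ and $\beta>\bR$. As $h\downarrow0$,
\[
\F(h)=\exp\Big[-\Big(\frac1{8\pi\beta}+o(1)\Big)\log^2(1/h)\,\log\log(1/h)\Big].
\]
\end{maintheorem}

So $\F$ vanishes faster than any power of $h$. In the low temperature SOS model, by contrast, it vanishes like $(h-\hw)^3$ \cite{Lac1}.

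\subsection{Other dimensions and other potentials}
In higher dimensions the temperature only affects a constant.

\begin{maintheorem}\label{thm:3}
Let $d\ge3$, and let $g_d$ be the expected number of visits of simple random walk on $\Z^d$ to its starting point. For every $\beta>0$ we have $\hw(\beta)=0$, and as $h\downarrow0$,
\[
\F(h)=\exp\Big[-\Big(\frac{g_d}{8d\beta}+o(1)\Big)\log^2(1/h)\Big].
\]
\end{maintheorem}

This is the rate found in \cite{GL} for the GFF with a reward on $[0,1]$. Our last result shows that SOS is the exception in the family of potentials joining it to the DG model. As before, a model is called rough if the variance at the center of a growing box is unbounded.

\begin{maintheorem}\label{thm:4}
Let $d=2$ and $1<p<2$, and replace $\cH$ by $\sum_{x\sim y}|\eta_x-\eta_y|^p$. For every $\beta>0$, we have $\hw(\beta)>0$ if and only if the model is rough.
\end{maintheorem}

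The following table collects the old and new answers to Question~\ref{q:1}.
\begin{center}
\begin{tabular}{lll}
\toprule
Model & Wetting transition & Reference\\
\midrule
SOS, $d=2$ & always & \cite{Cha}\\
GFF, $d=2$ & always & \cite{CV}\\
GFF, $d\ge3$ & never & \cite{BDZ}\\
\midrule
DG, $d=2$ & iff rough & Theorem~\ref{thm:1}\\
DG, $d\ge3$ & never & Theorem~\ref{thm:3}\\
$1<p<2$, $d=2$ & iff rough & Theorem~\ref{thm:4}\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Ideas from the proofs}
We start with a heuristic, which is the one-site computation of \cite{GL}. Let $p_n$ be the probability that a site of the free, rigid surface is at height $n$. A surface resting $n$ levels above the wall gains about $hp_n$ per site from contacts, and loses about $p_{n+1}$ per site from the excursions that the wall forbids. A small reward wins if $p_{n+1}/p_n\to0$. In other words, it wins if the force needed to hold one site down grows without bound. In the SOS model this force is the constant $4\beta$.

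The key idea of \cite{LMS} is that a large excursion of the DG surface is a \emph{harmonic pinnacle}: a harmonic function on a punctured box of radius $r$, rounded to integers. The rounding costs only $O(r^2)$, and a pinnacle of depth $n$ is held by a force of about $4\pi\beta n/\log r$. In the rigid phase the integer constraint cuts the pinnacle off at $r=n^{1+o(1)}$, so the force diverges with $n$. Setting the force equal to $\log(1/h)$ gives the rate in Theorem~\ref{thm:2}. In the rough phase there is no cutoff. The pinnacle is as wide as the box, its depth is of order $\log L$, and the force stays bounded.

Three steps turn this into a proof. First, reflection positivity makes the one-site computation an exact lower bound on $\F$. To use it for all $\beta>\bR$, we replace the Peierls estimates of \cite{LMS} by a bound on long high ridges.

Second, we bound $\F$ from above by Chalker's device of pushing contacts through the wall. For small $h$, it shows that the contacts of a bound surface must be held by a large force. Subtracting a harmonic function, as in \cite{LMS}, shows that each such contact is the tip of a deep pinnacle, and an entropy estimate shows that these are rare.

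Third, in the rough phase we need the force at a contact to be bounded, as in the scheme of \cite{CV}. We apply a constant force to one site of a torus. An inequality of Regev and Stephens-Davidowitz~\cite{RSD}, combined with translation invariance, shows that this site is then a global minimum with probability at least $1/2$. The surface around it hardly feels the wall, and the force can be read off directly.

\subsection{Open problems}
For $\beta>\bR$ we expect infinitely many first-order layering transitions accumulating at $h=0$, as in \cite{Lac2}. For $\beta\le\bR$ we do not determine the behavior of $\F$ near $\hw$. Our arguments do not cover $p>2$.

\subsection{Organization}
In \S\ref{sec:tools} we state the results we quote and prove two general bounds on the free energy. Theorems~\ref{thm:2} and~\ref{thm:3} are proved in \S\ref{sec:rigid}, Theorem~\ref{thm:1} in \S\ref{sec:rough}, and Theorem~\ref{thm:4} in \S\ref{sec:p}.

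\section{Tools and two bounds on the free energy}\label{sec:tools}

Let $B_r=\{-r,\dots,r\}^d$, and let $\partial\Lambda$ be the external boundary of $\Lambda$. We write $\pi^\xi_\Lambda$ for the model with boundary condition $\xi$, and
\[
\nu(\eta)=\pi_{\Lambda_L}(\eta)\,e^{hN(\eta)}\mathbf 1_{\{\eta\ge0\}}/W_L(h)
\]
for the wetting measure. Its single-site weight is $w$, where $w(k)=0$ for $k<0$, $w(0)=e^h$ and $w(k)=1$ for $k>0$. Since the potential is convex, the model with any single-site weights satisfies the FKG inequality and is stochastically increasing in its boundary condition.

By the GFF we mean the real-valued field $\varphi$ with density proportional to $e^{-\beta\cH(\varphi)}$. Its covariance is $(4d\beta)^{-1}$ times the Green's function of simple random walk. Let $G_r$ be the variance of $\varphi_0$ in $B_{\lfloor r\rfloor}$ with zero boundary condition. Then \cite[Chapter~1]{Law}
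\begin{equation}\label{eq:G}
G_r=\frac{\log r}{4\pi\beta}+O(1)\quad(d=2),\qquad G_r\uparrow\frac{g_d}{4d\beta}\quad(d\ge3).
\end{equation}

\subsection{Gaussian measures on lattices}

\begin{theorem}[\cite{RSD,FP}]\label{thm:lattice}
Let $A$ be a positive definite quadratic form on $\mathbb R^k$, let $\eta$ have law proportional to $e^{-A(\eta)}$ on a lattice $\cL\subset\mathbb R^k$, and put $M(f)=\E e^{\langle f,\eta\rangle}$. For all $f,g\in\mathbb R^k$:
\begin{enumerate}
\item[(a)] $M(f)^2M(g)^2\le M(f+g)M(f-g)$.
\item[(b)] $M(f)$ and $\Var\langle f,\eta\rangle$ can only decrease if $\cL$ is replaced by a sublattice, or $A$ by a larger form.
\item[(c)] $\Cov(\langle f,\eta\rangle^2,\langle g,\eta\rangle^2)\ge0$.
\item[(d)] $\sum_{\cL+f}e^{-A}\le\sum_{\cL}e^{-A}$, and $M(f)\le\exp(\frac12\Var\langle f,\varphi\rangle)$, where $\varphi$ has density proportional to $e^{-A}$ on $\mathbb R^k$.
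\end{enumerate}
\end{theorem}

Part (a) is \cite[Theorem~2.1]{RSD} after completing the square, and (c) is contained in \cite[Proposition~3.3]{RSD}. Part (b) is also from \cite{RSD}, and is stated in this form in \cite[\S2]{AHPS}. Part (d) is Gaussian domination \cite{FP}, a consequence of Poisson summation. Taking $f=g$ in (a) and iterating gives
\begin{equation}\label{eq:Mlower}
M(g)\ge\lim_{j\to\infty}M(2^{-j}g)^{4^j}=\exp\big(\tfrac12\Var\langle g,\eta\rangle\big).
\end{equation}

\subsection{The two phases}
Let $v_r=v_r(\beta)=\pi_{B_r}[\eta_0^2]$. We use the following results of Lammers, in which $\sgn0=0$.

\begin{theorem}[{\cite[\S1.2]{Lam}}]\label{thm:Lam}
Let $d=2$, and consider the potential $\beta|\eta_x-\eta_y|^p$ with $1<p\le2$.
\begin{enumerate}
\item[(a)] If $\sup_rv_r<\infty$, then $\pi_\Lambda$ converges locally to a probability measure $\pi$ as $\Lambda\uparrow\Z^2$, and $\pi[\sgn\eta_x\sgn\eta_y]\le Ce^{-m|x-y|}$ for some $C,m>0$.
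\item[(b)] Otherwise, there is $c>0$ such that $v_r\ge c\log(r+2)$ for all $r\ge0$.
\item[(c)] The set of $\beta>0$ for which the second case occurs is closed.
\end{enumerate}
\end{theorem}

For the DG model, $v_r$ is non-increasing in $\beta$ by Theorem~\ref{thm:lattice}(b), so the set in (c) is $(0,\bR]$. For $d\ge3$ the limit $\pi$ exists for every $\beta$, because the moment generating functions of $\pi_\Lambda$ increase with $\Lambda$ and are bounded, by parts (b) and (d) of the same theorem.

We call the model \emph{rigid} if $d\geq3$, or if $d=2$ and case (a) holds. Then $\pi$ is a Gibbs measure, invariant under the symmetries of $\Z^d$ and under $\eta\mapsto-\eta$. We put $p_n=\pi(\eta_0=n)>0$.

\subsection{Bounds on the free energy}
We first record the elementary properties of $\F$.

\begin{lemma}\label{lem:basic}
The limit in \eqref{eq:F} exists, $\F(0)=0$, and $\F(h)\ge h-\log(1+\sqrt{\pi/\beta})$.
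\end{lemma}
\begin{proof}
For every real $t$,
\begin{equation}\label{eq:theta}
\sum_{k\in\Z}e^{-\beta(k+t)^2}\le1+\sqrt{\pi/\beta}.
\end{equation}
Keeping only the bonds $\{x-e_1,x\}$ with $x\in\Lambda$ gives $Z_\Lambda\le(1+\sqrt{\pi/\beta})^{|\Lambda|}$. Both $Z_{\Lambda_L}$ and $Z_{\Lambda_L}W_L(h)$ are supermultiplicative over non-adjacent cubes, as one sees by setting $\eta=0$ between the cubes. So their exponential growth rates exist. The configuration $\eta\equiv0$ gives the last assertion.

Clearly $\F(0)\le0$. For the converse, place $\lfloor L/(\ell+2)\rfloor^d$ cubes of side $\ell$ in $\Lambda_L$, adjacent neither to each other nor to $\partial\Lambda_L$, and set $\eta=n$ on the rest of $\Lambda_L$. This gives
\[
Z_{\Lambda_L}W_L(0)\ge e^{-O(n^2L^{d-1})}\big(Z_{\Lambda_\ell}\,\pi_{\Lambda_\ell}(\eta\ge-n)\big)^{\lfloor L/(\ell+2)\rfloor^d}.
\]
Let $L\to\infty$, then $n\to\infty$, and then $\ell\to\infty$.
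\end{proof}

The next lemma is a form of Chalker's argument \cite{Cha,CV}. Put
\[
S_x=\sum_{y\sim x}\eta_y,\qquad\Theta(s)=\sum_{j\ge0}e^{-\beta(2dj^2+2js)}.
\]

\begin{lemma}\label{lem:push}
For all $\beta$, $h$ and $L$,
\[
\log W_L(h)\le\sum_{x\in\Lambda_L}\nu\big[h-\log\Theta(S_x);\ \eta_x=0\big].
\]
\end{lemma}
\begin{proof}
Let $\eta\ge0$, and let $\psi\ge0$ be an integer-valued function supported on the contacts of $\eta$. The pair $(\eta,\psi)$ is recovered from $\eta-\psi$ by taking positive and negative parts. Since $(\psi_x-\psi_y)^2\le\psi_x^2+\psi_y^2$,
\[
\cH(\eta-\psi)=\cH(\eta)+\cH(\psi)+2\sum_x\psi_xS_x\le\cH(\eta)+\sum_x\big(2d\psi_x^2+2\psi_xS_x\big).
\]
Summing $\pi_{\Lambda_L}(\eta-\psi)$ over all pairs, we get
\[
1\ge\pi_{\Lambda_L}\Big[\prod_{x:\eta_x=0}\Theta(S_x);\ \eta\ge0\Big]=W_L(h)\,\nu\Big[\prod_{x:\eta_x=0}e^{-h}\Theta(S_x)\Big],
\]
with products over $x\in\Lambda_L$. Now apply Jensen's inequality.
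\end{proof}

The lower bound uses reflection positivity, which was applied to other aspects of wetting in \cite{Vel09}.

\begin{lemma}\label{lem:onesite}
If the model is rigid, then for all $h\ge0$ and $n\ge0$,
\[
e^{\F(h)}\ge1+(e^h-1)p_n-\pi(\eta_0>n).
\]
\end{lemma}
\begin{proof}
For a box $Q$ let $U_Q=\prod_{x\in Q}w(\eta_x+n)$. By symmetry, the right-hand side above is $\pi[U_{\{0\}}]$. Let $Q'$ be the mirror image of $Q$ in the hyperplane that bisects the bonds leaving one of its faces. The kernel $e^{-\beta(a-b)^2}$ is positive definite, so $\pi_\Lambda$ is reflection positive whenever $\Lambda$ is symmetric about this hyperplane. Cauchy--Schwarz and the limit $\Lambda\uparrow\Z^d$ give $\pi[U_{Q\cup Q'}]\ge\pi[U_Q]^2$. By induction, if $L$ is a power of $2$,
\begin{equation}\label{eq:RP}
\pi[U_{\Lambda_L}]\ge\pi[U_{\{0\}}]^{L^d}.
\end{equation}

To bound the left-hand side, condition on the heights outside the concentric cube of side $L-2$. If $U_{\Lambda_L}\neq0$, then $\eta+n$ has a boundary condition $\xi\ge0$ on this cube. The function $e^{hN}$ is decreasing on $\{\eta\ge0\}$, so
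\[
\pi^\xi_{\Lambda_{L-2}}[e^{hN};\eta\ge0]\le\pi^\xi_{\Lambda_{L-2}}[e^{hN}\mid\eta\ge0]\le\pi_{\Lambda_{L-2}}[e^{hN}\mid\eta\ge0]=\frac{W_{L-2}(h)}{W_{L-2}(0)}.
\]
The outer layer of $\Lambda_L$ contributes a factor of at most $e^{2dhL^{d-1}}$. Combine this with \eqref{eq:RP}, take $L^d$-th roots, and use $\F(0)=0$.
\end{proof}

\begin{lemma}\label{lem:legendre}
Suppose that the model is rigid and $n^{-1}\log p_n\to-\infty$. Let $0<h\le1$, and let $n\geq0$ maximize $(4/h)^np_n$. Then $\F(h)\ge\log(1+hp_n/2)>0$.
\end{lemma}
\begin{proof}
By maximality, $\pi(\eta_0>n)\le p_n\sum_{j\ge1}(h/4)^j\le hp_n/2$. Apply Lemma~\ref{lem:onesite}.
\end{proof}

\section{The rigid phase: Proofs of Theorems~\ref{thm:2} and~\ref{thm:3}}\label{sec:rigid}

In view of \eqref{eq:G}, Theorems~\ref{thm:2} and~\ref{thm:3} are both contained in the second of the following estimates. Constants in this section may depend on $\beta$ and $d$.

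\begin{theorem}\label{thm:rigid}
If the DG model is rigid, then
\begin{align}
p_n&=\exp\Big[-(1+o(1))\frac{n^2}{2G_n}\Big]&&\text{as }n\to\infty,\label{eq:tail}\\
\F(h)&=\exp\Big[-\big(\tfrac12+o(1)\big)\,G_{\log(1/h)}\log^2(1/h)\Big]&&\text{as }h\downarrow0.\label{eq:rate}
\end{align}
\end{theorem}

For $d=2$ and large $\beta$, Eq.~\eqref{eq:tail} is the large deviation estimate of \cite{LMS}. We need it for all $\beta>\bR$, so we give a proof.

\subsection{Proof of Theorem~\ref{thm:rigid}, Eq.~\eqref{eq:tail}}
The lower bound comes from adding a rounded pinnacle to the surface. Let $r=\lfloor(n/\log n)^{2/d}\rfloor$, so that $G_r\sim G_n$. Let $\phi$ be harmonic on $B_r\setminus\{0\}$, equal to $n$ at $0$, and zero outside $B_r$. Then $\beta\cH(\phi)=n^2/(2G_r)$. The function $\psi=\lfloor\phi\rfloor$ satisfies
\[
\cH(\psi)^{1/2}\le\cH(\phi)^{1/2}+O(r^{d/2})=(1+o(1))\,\cH(\phi)^{1/2}.
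\]
Since $\cH(\psi+\eta)+\cH(\psi-\eta)=2\cH(\psi)+2\cH(\eta)$, convexity gives
\[
\pi_\Lambda(\psi+\eta)+\pi_\Lambda(\psi-\eta)\ge2e^{-\beta\cH(\psi)}\pi_\Lambda(\eta)\qquad(\Lambda\supset B_r).
\]
Summing over $\eta$ with $\eta_0=0$ and letting $\Lambda\uparrow\Z^d$ yields $p_n\ge e^{-\beta\cH(\psi)}p_0$, as required.

For $d\ge3$ the upper bound is immediate from Theorem~\ref{thm:lattice}(d). For $d=2$ we must show that a pinnacle cannot have a wide base, and the next lemma does this. It combines a log-concavity property in the spirit of \cite[\S8.2]{She} with the Ising representation of the signs used in \cite{LO}.

\begin{lemma}\label{lem:ridge}
Let $d=2$ and $\beta>\bR$. There are $c,j,R_0>0$ such that, for every horizontal segment $I$ of $R\ge R_0$ sites and every $k\ge j$,
\[
\pi(\eta\ge k\text{ on }I)\le e^{-ckR}.
\]
\end{lemma}
\begin{proof}
For $k\in\Z$ let $Q(k)=\pi(\eta\ge k\text{ on }I)$, and define $Q_\Lambda(k)$ in the same way for $\Lambda\supset I$. We first show that $Q$ is log-concave. Suppose that $\eta$ has boundary condition $-1$ and is at least $k$ on $I$, while $\eta'$ has boundary condition $0$ and is at least $k-1$ on $I$. Then $\eta\vee\eta'$ has boundary condition $0$ and is at least $k$ on $I$, while $\eta\wedge\eta'$ has boundary condition $-1$ and is at least $k-1$ on $I$. By convexity,
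\[
\cH(\eta\vee\eta')+\cH(\eta\wedge\eta')\le\cH(\eta)+\cH(\eta').
\]
The four functions theorem \cite{AD}, followed by a shift of the boundary condition $-1$ to $0$, gives $Q_\Lambda(k+1)Q_\Lambda(k-1)\le Q_\Lambda(k)^2$. This passes to the limit.

Next we compare $Q(j)$ with $Q(-j)$. Under $\pi_\Lambda$ and given $|\eta|$, the signs of the non-zero heights form a ferromagnetic Ising model with couplings $2\beta|\eta_x||\eta_y|$ and no external field. Let $a,b$ be the endpoints of $I$. By Griffiths' inequalities, the conditional expectation of $\sgn\eta_a\sgn\eta_b$ is non-negative, and does not increase when the couplings outside $I$ are deleted. So it is at least $\tanh(2\beta j^2)^{R-1}$ when $|\eta|\ge j$ on $I$. Hence, by Theorem~\ref{thm:Lam}(a),
\[
Q(j)\tanh(2\beta j^2)^{R-1}\le\pi[\sgn\eta_a\sgn\eta_b]\le Ce^{-m(R-1)}.
\]
On the other hand, $Q(-j)\ge\pi(\eta_0\ge-j)^R$ by FKG. Fix an integer $j$ so large that both $\tanh(2\beta j^2)$ and $\pi(\eta_0\ge-j)$ exceed $e^{-m/4}$. Then $Q(j)/Q(-j)\le e^{-mR/4}$ for all large $R$. By log-concavity, for $k\ge j$,
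\[
Q(k)\le Q(-j)\big(Q(j)/Q(-j)\big)^{(k+j)/(2j)}\le e^{-mkR/(8j)}.\qedhere
\]
\end{proof}

Fix $\delta\in(0,\frac12)$ and let $R=\lfloor n/\sqrt{\log n}\rfloor$. For $1\le i\le R$, let $I_i=\{1,\dots,R\}\times\{i\}$, let $a_i$ be the average of $\eta$ on $I_i$, and let $D_i$ be the sum of the squared gradients along $I_i$. Put $D=\sum_iD_i$. If $D\le\delta^2n^2$, then some $D_i$ is at most $\delta^2n^2/R$, and by Cauchy--Schwarz the oscillation of $\eta$ on that $I_i$ is at most $\delta n$. According to whether $a_i\le2\delta n$ or not,
\begin{equation}\label{eq:three}
\pi(\eta_0\ge n)\le\pi(D>\delta^2n^2)+\sum_{i=1}^R\Big(\pi\big(\eta_0-a_i\ge(1-2\delta)n\big)+\pi(\eta\ge\delta n\text{ on }I_i)\Big).
\end{equation}
By Lemma~\ref{lem:ridge}, the last probability is at most $\exp(-c\delta nR)$.

For the first, let $t$ be a real vector indexed by the at most $R^2$ bonds that appear in $D$. In the GFF, $\langle t,\nabla\varphi\rangle$ has variance at most $|t|^2/(2\beta)$. So $\pi[e^{\langle t,\nabla\eta\rangle}]\le e^{|t|^2/(4\beta)}$ by Theorem~\ref{thm:lattice}(d). Averaging over independent $\mathcal N(0,\beta)$ coordinates of $t$ gives $\pi[e^{\beta D/2}]\le2^{R^2/2}$. The first probability is therefore at most $\exp(R^2-\beta\delta^2n^2/2)$. Both bounds so far are $\exp(-\omega(n^2/\log n))$.

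For the middle term, let $\mathfrak a(x)=\frac2\pi\log(1+|x|)+O(1)$ be the potential kernel \cite[\S1.6]{Law}. As $\Lambda\uparrow\Z^2$, the variance of the GFF analog of $\eta_0-a_i$ tends to
\[
\frac1{8\beta}\Big(\frac2R\sum_{x\in I_i}\mathfrak a(x)-\frac1{R^2}\sum_{x,y\in I_i}\mathfrak a(x-y)\Big)\le\frac{\log R}{4\pi\beta}+O(1)=(1+o(1))G_n.
\]
By Theorem~\ref{thm:lattice}(d), the middle probability is at most $\exp[-((1-2\delta)^2-o(1))\,n^2/(2G_n)]$. Insert the three bounds in \eqref{eq:three} and let $\delta\downarrow0$.\qed

\subsection{Proof of Theorem~\ref{thm:rigid}, lower bound in Eq.~\eqref{eq:rate}}
Let $\lambda=\log(4/h)$. By \eqref{eq:tail}, Lemma~\ref{lem:legendre} applies, and it remains to locate a maximizer of $\lambda n+\log p_n$. Write $n=s\lambda G_\lambda$. Uniformly for $s\in[\frac1{10},3]$ we have $G_n\sim G_\lambda$, and so
\[
\lambda n+\log p_n=\big(s-\tfrac12s^2+o(1)\big)\lambda^2G_\lambda.
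\]
For $s<\frac1{10}$ the left-hand side is at most $\frac1{10}\lambda^2G_\lambda$. For $s>3$ it is negative, since then $n/G_n\ge(3-o(1))\lambda$. Thus every maximizer has $s=1+o(1)$, and for it $p_n=\exp[-(\frac12+o(1))\lambda^2G_\lambda]$. The factor $h/2$ in Lemma~\ref{lem:legendre} is absorbed in the error term.\qed

\subsection{Proof of Theorem~\ref{thm:rigid}, upper bound in Eq.~\eqref{eq:rate}}
Fix an integer $r\ge1$, and call $x$ \emph{interior} if $x+B_r\subset\Lambda_L$. Let $\mathfrak h$ be the exit distribution from $B_r$ of simple random walk started at $0$. The depth of the surface at an interior site $x$ is measured by
\[
X_x=\sum_{y\in\partial B_r}\mathfrak h(y)\,\eta_{x+y}-\eta_x.
\]
We first show that only a deep pinnacle can exert a large force on a contact.

\begin{lemma}\label{lem:pinnacle}
There is $C_1=C_1(\beta,d)$ such that the following holds for all $h\le1$, $r\ge1$ and interior $x$. Let $\nu'$ be $\nu$ conditioned on $\eta_x=0$ and on the heights outside $x+B_r$. Then
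\[
\nu'[2d\beta+2\beta S_x]\le X_x/G_r+C_1r^{d/2}.
\]
\end{lemma}
\begin{proof}
Translate $x$ to $0$. Let $\phi$ be harmonic on $B_r\setminus\{0\}$ and equal to $\eta$ elsewhere. By the maximum principle, $\phi\ge0$. Write $\eta=\phi+\sigma$. As $\sigma$ is supported on the set where $\phi$ is harmonic, $\cH(\eta)=\cH(\phi)+\cH(\sigma)$. So under $\nu'$ the residue $\sigma$ has weight
\[
e^{-\beta\cH(\sigma)}\prod_{y\in B_r\setminus\{0\}}w(\phi_y+\sigma_y),\qquad\sigma_y\in\Z-\phi_y.
\]
The choice $\sigma=\lceil\phi\rceil-\phi$ has weight at least $e^{-2d\beta|B_r|}$. Keeping one bond per site and using \eqref{eq:theta} at $\beta/2$,
\[
\nu'\big[e^{\beta\cH(\sigma)/2}\big]\le e^{(2d\beta+1)|B_r|}\sum_\sigma e^{-\beta\cH(\sigma)/2}\le\Big(e^{2d\beta+1}\big(1+\sqrt{2\pi/\beta}\big)\Big)^{|B_r|}.
\]
By Jensen's inequality, $\nu'[\cH(\sigma)]=O(r^d)$. Since $\sigma_0=0$, we have $\sum_{y\sim0}\sigma_y\le\sqrt{2d\,\cH(\sigma)}$, and so this sum has mean at most $O(r^{d/2})$.

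It remains to compute the contribution of $\phi$. Let $u$ be the harmonic extension to $B_r$ of the values on $\partial B_r$, so that $u_0=X_0$. Let $g_y=\Cov(\varphi_0,\varphi_y)$ for the GFF in $B_r$, so that $g_0=G_r$ and $2\beta\sum_{y\sim0}(g_0-g_y)=1$. Then $\phi=u-X_0\,g/G_r$, whence $2\beta\sum_{y\sim0}\phi_y=X_0/G_r$.
\end{proof}

Now let $\lambda=\log(1/(4h))$, and choose
\[
r=\big\lfloor(\lambda/\log\lambda)^{2/d}\big\rfloor,\qquad t=G_r\big(\lambda-C_1r^{d/2}\big),\qquad q=e^{-t^2/(2G_r)}.
\]
Then $q=\exp[-(\frac12+o(1))\lambda^2G_\lambda]$ as $h\downarrow0$, so it suffices to prove $\F(h)\le q$. We take $h$ so small that $t>0$ and $4h(2r+2)^d\le1$.

We have $\log\Theta(s)\ge\log(1+e^{-2d\beta-2\beta s})$, and the right-hand side is convex and decreasing in $s$. If $x$ is interior and $X_x\le t$, Lemma~\ref{lem:pinnacle} and Jensen's inequality give
\[
\nu'[\log\Theta(S_x)]\ge\log(1+4h)\ge2h.
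\]
In Lemma~\ref{lem:push}, such contacts therefore contribute at most $-h$ each, and all others at most $h$ each. If $Y$ is the number of interior sites with $X_x>t$, we obtain
\begin{equation}\label{eq:WY}
\log W_L(h)\le-h\,\nu[N]+2h\,\nu[Y]+O(rL^{d-1}).
\end{equation}

To bound $\nu[Y]$, split the interior sites into their $(2r+2)^d$ classes modulo $2r+2$; a similar splitting is used in \cite{GL}. Let $\mathcal C$ be one class and $Y_{\mathcal C}$ its contribution to $Y$. The boxes $x+B_r$, $x\in\mathcal C$, are disjoint and non-adjacent. By the Markov property, the GFF analogs of $(X_x)_{x\in\mathcal C}$ are independent centered Gaussians of variance $G_r$. For $\mathcal A\subset\mathcal C$, Theorem~\ref{thm:lattice}(d) applied to $\sum_{x\in\mathcal A}X_x$ shows that $\pi_{\Lambda_L}(X_x>t\text{ for all }x\in\mathcal A)\le q^{|\mathcal A|}$. Summing over $\mathcal A$ gives
\[
\pi_{\Lambda_L}\big[2^{Y_{\mathcal C}}\big]\le(1+q)^{|\mathcal C|}.
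\]
The relative entropy of $\nu$ with respect to $\pi_{\Lambda_L}$ is $\mathcal E=h\,\nu[N]-\log W_L(h)\ge0$. The entropy inequality yields $\nu[Y_{\mathcal C}]\log2\le\mathcal E+q|\mathcal C|$. Summing over the classes,
\[
2h\,\nu[Y]\le4h(2r+2)^d\mathcal E+4hqL^d\le\mathcal E+qL^d.
\]
When we insert this in \eqref{eq:WY}, the terms $h\,\nu[N]$ cancel and leave
\[
2\log W_L(h)\le qL^d+O(rL^{d-1}).
\]
Thus $\F(h)\le q$. This completes the proofs of Theorems~\ref{thm:rigid}, \ref{thm:2} and~\ref{thm:3}.\qed

\section{The rough phase: Proof of Theorem~\ref{thm:1}}\label{sec:rough}

In this section $d=2$ and $\beta\le\bR$. The main step is the following bound on the neighbors of a contact.

\begin{proposition}\label{prop:force}
There is an absolute constant $C_2$ such that, with $k=\lceil\beta^{-1/2}\rceil$,
\[
\nu[\,2\beta kS_x\mid\eta_x=0\,]\le C_2\qquad\text{for all $\beta\le\bR$, $h\ge0$, $L\ge1$ and $x\in\Lambda_L$.}
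\]
\end{proposition}

\subsection{Pulling down one site of a torus}
Let $T$ be a two-dimensional discrete torus of odd side length, and let $|x|$ be the $\ell^\infty$ distance from $x\in T$ to $0$. Let $\P$ be the DG model on $T$ with $\eta_0=0$, and $M(f)=\E e^{\langle f,\eta\rangle}$. If $\sum_yf(y)=0$, then $\langle f,\eta\rangle$ depends only on the gradient of $\eta$, whose law is translation invariant. So for
\[
f_x=|T|^{-1}-\delta_x,
\]
the quantity $M(\tau f_x)$ does not depend on $x$. For $\tau>0$ define
\[
\P_\tau(\eta)=\P(\eta)\,e^{\tau\langle f_0,\eta\rangle}/M(\tau f_0).
\]
This is the surface pulled down at the origin by a force $\tau$, and held up by an equal force spread over the torus.

\begin{lemma}\label{lem:min}
For every $\tau>0$ and $x\in T$,
\[
\P_\tau(\eta_x<0)\le\exp\big(-\tfrac18\tau^2\Var_{\P}\eta_x\big).
\]
\end{lemma}
\begin{proof}
Let $f=\frac\tau2(f_0+f_x)$ and $g=\frac\tau2(f_0-f_x)=\frac\tau2(\delta_x-\delta_0)$. Then $f+g=\tau f_0$ and $f-g=\tau f_x$. By Theorem~\ref{thm:lattice}(a) and translation invariance, $M(f)M(g)\le M(\tau f_0)$. Hence
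\[
\P_\tau(\eta_x<0)\le\E_\tau e^{-\langle g,\eta\rangle}=\frac{M(f)}{M(\tau f_0)}\le\frac1{M(g)},
\]
and \eqref{eq:Mlower} completes the proof.
\end{proof}

Roughness enters only in the next lemma.

\begin{lemma}\label{lem:half}
There is an absolute constant $C_3$ such that $\P_\tau(\eta\ge0)\ge\frac12$ for $\tau=C_3\sqrt\beta$, for all $\beta\le\bR$ and all $T$.
\end{lemma}
\begin{proof}
Let $|x|=r+1\ge1$, and let $j=\lfloor\sqrt{\bR/\beta}\rfloor$. Then $\beta j^2\le\bR$ and $j^2\ge\bR/(4\beta)$. Consider the sublattice of functions that take values in $j\Z$ and are supported in $x+B_r$. On it, the model is $j$ times the DG model in $x+B_r$ at inverse temperature $\beta j^2$. By Theorem~\ref{thm:lattice}(b), and by Theorem~\ref{thm:Lam}(b) at $\bR$,
\[
\Var_\P\eta_x\ge j^2v_r(\beta j^2)\ge j^2v_r(\bR)\ge\frac{c_0}\beta\log(1+|x|),
\]
where $c_0>0$ is absolute. Lemma~\ref{lem:min} and a union bound give
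\[
\P_\tau(\min\eta<0)\le\sum_{n\ge1}8n\,(1+n)^{-c_0C_3^2/8},
\]
which is at most $\frac12$ if $C_3$ is large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:force}}
Fix $\tau$ as in Lemma~\ref{lem:half}. We may view $\P_\tau$ as a measure on height functions modulo constants, with weight $\exp(-\beta\cH(\eta)+\tau\langle f_0,\eta\rangle)$. The map $\eta\mapsto\eta+k\delta_0$ is a bijection of this space. For the representative with $\eta_0=0$, it changes $\cH$ by $4k^2-2kS_0$, and $\langle f_0,\eta\rangle$ by $-k(1-|T|^{-1})$. Therefore
\begin{equation}\label{eq:shift}
\E_\tau e^{2\beta kS_0}=e^{4\beta k^2+\tau k(1-|T|^{-1})}\le e^{4\beta k^2+\tau k}.
\end{equation}
Let $\P_\tau^+=\P_\tau(\,\cdot\mid\eta\ge0)$. By Jensen's inequality, Lemma~\ref{lem:half} and \eqref{eq:shift},
\[
\E^+_\tau[2\beta kS_0]\le\log2+4\beta k^2+\tau k.
\]
Since $\sqrt\beta\,k\le1+\sqrt{\bR}$, the right-hand side is at most an absolute constant $C_2$.

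Now translate $x$ to the origin, and take $T$ large enough to contain the translated box $\Lambda=\Lambda_L-x$ and its boundary. The density of $\nu(\,\cdot\mid\eta_x=0)$ with respect to $\P_\tau^+$ is proportional to
\[
\mathbf 1_{\{\eta=0\text{ outside }\Lambda\}}\;e^{hN(\eta)}\;e^{-\tau|T|^{-1}\sum_y\eta_y},
\]
where $N$ counts the contacts in $\Lambda$. Each factor is non-negative and decreasing on $\{\eta\ge0\}$, while $S_0$ is increasing. The FKG inequality for $\P_\tau^+$ gives $\nu[S_x\mid\eta_x=0]\le\E_\tau^+[S_0]$.\qed

\subsection{Proof of Theorem~\ref{thm:1}}
Part (i) follows from Theorem~\ref{thm:2}, and the upper bound in (ii) from Lemma~\ref{lem:basic}. For the lower bound, keep the terms $0\le j\le k$ of $\Theta$ to get
\[
\Theta(s)\ge1+k\,e^{-4\beta k^2-2\beta ks}\qquad(s\ge0).
\]
The logarithm of the right-hand side is convex and decreasing in $s$. By Jensen's inequality and Proposition~\ref{prop:force},
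\[
\nu[\log\Theta(S_x)\mid\eta_x=0]\ge\log\big(1+ke^{-4\beta k^2-C_2}\big)\ge\log\big(1+c\beta^{-1/2}\big)
\]
for an absolute $c>0$. If $e^h-1\le c\beta^{-1/2}$, every term in Lemma~\ref{lem:push} is therefore non-positive. So $W_L(h)\le1$ for all $L$, and $\F(h)=0$.\qed

\section{Extension to $1<p<2$: Proof of Theorem~\ref{thm:4}}\label{sec:p}

Let $d=2$ and $V(k)=\beta|k|^p$. The FKG inequality and Theorem~\ref{thm:Lam} still apply, and the proof of Lemma~\ref{lem:basic} again shows that $\F$ exists and $\F(0)=0$. By Bernstein's theorem,
\begin{equation}\label{eq:mix}
e^{-V(k)}=\int_0^\infty e^{-\kappa k^2}\rho(d\kappa)
\end{equation}
for a probability measure $\rho$ on $(0,\infty)$. The model is thus a mixture of DG models with random conductances $\kappa=(\kappa_e)$. The use of such mixtures to extend the lattice inequalities goes back to \cite{AHPS}.

\subsection{The rigid case}
By \eqref{eq:mix}, the kernel $e^{-V(a-b)}$ is positive definite, so Lemmas~\ref{lem:onesite} and~\ref{lem:legendre} hold with the same proofs. Lemma~\ref{lem:ridge} holds as well. The only change is that the Ising coupling between sites with absolute heights $a,b\ge j$ is now $\frac12(V(a+b)-V(a-b))\ge\frac12V(2j)$.

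Fix a bond $e$ and apply \eqref{eq:mix} on all other bonds. Given their conductances, they define a positive definite form on the height functions on $\Lambda$, and $\{\nabla_e\eta=k\}$ is a translate of the lattice $\{\nabla_e\eta=0\}$. By Theorem~\ref{thm:lattice}(d), $\pi_\Lambda(\nabla_e\eta=k)\le e^{-V(k)}$, and the same holds for $\pi$. Let $I$ be a horizontal segment of $R\ge R_0$ sites containing $0$. If $\eta_0\ge n$, then either $\eta\ge n/2$ on $I$, or some gradient along $I$ exceeds $n/(2R)$ in absolute value. So for large $n$,
\[
p_n\le e^{-cnR/2}+R\sum_{|k|>n/(2R)}e^{-\beta|k|^p}.
\]
Since $p>1$ and $R$ is arbitrary, $n^{-1}\log p_n\to-\infty$. Lemma~\ref{lem:legendre} gives $\hw=0$.

\subsection{The rough case}
Define $\P$, $M$ and $\P_\tau$ on the torus as in \S\ref{sec:rough}, with the potential $V$. All exponential moments are finite because $p>1$. We first recover the two lattice inequalities used there.

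The conductances have law proportional to $Z(\kappa)\prod_e\rho(d\kappa_e)$, where $Z(\kappa)$ is the DG partition function. By Theorem~\ref{thm:lattice}(c),
\[
\partial_{\kappa_e}\partial_{\kappa_{e'}}\log Z(\kappa)=\Cov_\kappa\big((\nabla_e\eta)^2,(\nabla_{e'}\eta)^2\big)\ge0,
\]
so $\kappa$ satisfies the FKG inequality. The conditional moment generating function $M_\kappa(f)$ is decreasing in $\kappa$ by Theorem~\ref{thm:lattice}(b). Using FKG, Theorem~\ref{thm:lattice}(a) and Cauchy--Schwarz in turn,
\begin{align*}
M(f)M(g)\le\E[M_\kappa(f)M_\kappa(g)]&\le\E\sqrt{M_\kappa(f+g)M_\kappa(f-g)}\\
&\le\sqrt{M(f+g)M(f-g)}.
\end{align*}
Thus \eqref{eq:Mlower} and Lemma~\ref{lem:min} remain valid.

Next let $|x|=r+1$, and multiply the weight of $\eta$ by $\exp(-s\sum_{y\notin x+B_r}\eta_y^2)$, with $s\geq0$. For the same reason as above, $\kappa$ satisfies FKG for each $s$. Hence
\[
\Cov(\eta_x^2,\eta_y^2)=\E\Cov_\kappa(\eta_x^2,\eta_y^2)+\Cov\big(\E_\kappa\eta_x^2,\E_\kappa\eta_y^2\big)\ge0
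\]
by parts (c) and (b) of Theorem~\ref{thm:lattice}. So the second moment of $\eta_x$ is non-increasing in $s$, and letting $s\to\infty$ gives $\Var_\P\eta_x\ge v_r$. As in Lemma~\ref{lem:half}, Theorem~\ref{thm:Lam}(b) now provides $\tau=\tau(\beta,p)$ with $\P_\tau(\eta\ge0)\ge\frac12$ for all $T$.

Let $J_x=\sum_{y\sim x}(V(\eta_y+1)-V(\eta_y))$, which is increasing in $\eta$. If $\eta\ge0$, lowering a set of contacts to height $-1$ increases the energy by at most the sum of $J_x$ over that set. The proof of Lemma~\ref{lem:push} then gives
\begin{equation}\label{eq:pushp}
\log W_L(h)\le\sum_{x\in\Lambda_L}\nu\big[h-\log(1+e^{-J_x});\ \eta_x=0\big].
\end{equation}
As in \eqref{eq:shift}, the bijection $\eta\mapsto\eta+\delta_0$ yields
\[
\E_\tau\exp\Big(\sum_{y\sim0}\big(V(\eta_y)-V(\eta_y-1)\big)\Big)\le e^\tau.
\]
The second differences of $V$ are at most $2\beta$, so $\E_\tau e^{J_0}\le e^{\tau+8\beta}$. The FKG comparison in the proof of Proposition~\ref{prop:force} gives $\nu[J_x\mid\eta_x=0]\le\log2+\tau+8\beta$. By Jensen's inequality and \eqref{eq:pushp},
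\[
\hw\ge\log\big(1+\tfrac12e^{-\tau-8\beta}\big)>0,
\]
which completes the proof.\qed

\end{document}
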